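\documentclass[aps,pra,onecolumn]{revtex4}
\usepackage{amsmath,amssymb}
\newcommand\bk{\mathbf{k}}
\newcommand\br{\mathbf{r}}
\newcommand\by{\mathbf{y}}
\newcommand\bz{\mathbf{z}}
\newcommand\up{\uparrow}
\newcommand\dn{\downarrow}
\newcommand\cA{\mathcal{A}}
\newcommand\cL{\mathcal{L}}
\newcommand\cN{\mathcal{N}}

\begin{document}
\title{Rigorous Bounds and Limiting Laws for the Equation of State\\
of the Attractive Fermi Gas in Two Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Rigorous results are obtained for the ground-state energy of the
two-dimensional unpolarized Fermi gas with zero-range attraction, in the
thermodynamic limit. The Hamiltonian is written exactly as a sum of squares.
This gives a closed-form lower bound on the equation of state through the
crossover and the BCS regime, and it determines the leading interaction energy
in both limits. With $x=\ln(k_Fa)$, the energy in units of the free-gas value
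is $1-1/x+O(x^{-2}\ln x)$ as $x\to\infty$. As $x\to-\infty$ it exceeds the
energy of free dimers by $[1+o(1)]/(4|x|)$. The latter is the energy of a dilute
repulsive Bose gas, derived here from the fermionic Hamiltonian with no
assumption about dimer formation or dimer-dimer scattering. Consequences for the
contact and for pair coherence are given.
\end{abstract}

\maketitle

Any trial state bounds the energy of a many-fermion system from above. Useful
bounds from below are much harder to find, particularly when the forces are
attractive and the particles bind. When the two kinds of bound meet, they fix
the equation of state (EOS) without extrapolation in system size and without a
hypothesis about the ground state.

The two-dimensional (2D) Fermi gas with zero-range attraction is a natural place
to seek such bounds. It is realized with cold atoms \cite{Makhalov}, and its
whole BCS-BEC crossover is governed by one parameter, $x=\ln(k_Fa)$. Its EOS has
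been computed by fixed-node diffusion Monte Carlo \cite{Bertaina,Galea} and,
without the fixed-node error, by Shi, Chiesa, and Zhang \cite{Shi}, who used
auxiliary-field quantum Monte Carlo (AFQMC). Their data cover
$-0.41<x<6.35$ and are extrapolated from systems of up to about 120 particles.
They are continued to all $x$ by two asymptotic forms. The form on the BCS side
comes from perturbation theory \cite{Engelbrecht}, which has since been carried
to third order \cite{Beane}. The form on the BEC side treats the dimers as
elementary bosons \cite{Schick,Petrov}, a picture supported in three dimensions
by diagrammatic calculations \cite{Leyronas}.

To our knowledge, neither form has been proved for this gas, even to leading
order. For \emph{repulsive} fermions the first-order term is a theorem
\cite{LSS}, and the second-order term is known as an upper bound \cite{HSS}. The
energy of \emph{elementary} 2D bosons was established by Lieb and Yngvason
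\cite{LY}. A Bose gas of fermion pairs has been derived within
Bogoliubov-Hartree-Fock theory \cite{BHS}, but mean-field theory misses the
logarithm that governs the 2D problem. For the zero-range attractive gas itself,
even stability was open until the recent work of Goto \cite{Goto}. Using
spin-reflection positivity \cite{Lieb}, Goto showed that $N$ pairs have energy
at least $-N\epsilon_B$, where $\epsilon_B$ is the two-body binding energy. That
bound contains neither the Fermi pressure nor the repulsion between dimers.

In this paper we prove a lower bound that contains the Fermi pressure, and we
prove the leading terms of both asymptotic forms. The main tool is an operator
identity. It implies Goto's inequality for the unpolarized gas, and it also
exhibits the remainder in that inequality as a sum of local positive terms. The
kinetic energy of the dimers and their repulsion are extracted from this
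remainder.

We use the lattice model of Ref.~\cite{Shi} with the Hubbard dispersion, and set
$\hbar^2/2m=1$. There are $N$ particles \emph{of each spin} on a torus of side
$L$ and lattice parameter $\Delta$, so that $\rho=N/L^2$ and $k_F^2=4\pi\rho$.
With $\int d\br\equiv\Delta^2\sum_\br$ and $\int_\bk\equiv L^{-2}\sum_\bk$,
\begin{equation}
\hat H=\sum_{\bk\sigma}\varepsilon_\bk n_{\bk\sigma}
-g\int d\br\,b^\dagger(\br)b(\br),\qquad
\frac1g=\int_\bk\frac1{2\varepsilon_\bk+\epsilon_B}.
\label{eq:H}
\end{equation}
Here $\varepsilon_\bk=(4-2\cos k_1\Delta-2\cos k_2\Delta)/\Delta^2$,
$b(\br)=c_\dn(\br)c_\up(\br)$,
$c_\sigma(\br)=L^{-1}\sum_\bk e^{i\bk\cdot\br}c_{\bk\sigma}$, and
$\epsilon_B=8e^{-2\gamma}/a^2$, with $\gamma$ Euler's constant. We take
$\Delta\to0$ at fixed $N$, and then $N\to\infty$ at fixed $\rho$. The tuning of
$1/g$ differs from that of Ref.~\cite{Shi} by an amount that vanishes in these
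limits. Since the energy is monotone in $g$, this affects none of our
statements.

Let $E_0$ be the ground-state energy, and let $e(x)$ be any limit point of
$E_0/(Nk_F^2)$, the energy in units of the free-gas value. Free dimers have
$e_B(x)=-\epsilon_B/k_F^2=-2e^{-2(x-x_0)}$, where $x_0=\ln2-\gamma\approx0.116$.
Goto's bound is $e\ge e_B$, and BCS theory gives $e=1+e_B$. We prove three
statements. For every $x>x_0$,
\begin{equation}
e(x)\ge1-\frac2s-\frac1{s^2},\qquad\text{where}\quad s+\ln s=1+2(x-x_0).
\label{eq:bound}
\end{equation}
In the BCS limit,
\begin{equation}
e(x)=1-\frac1x+O\!\left(\frac{\ln x}{x^2}\right),\qquad x\to+\infty.
\label{eq:bcs}
\end{equation}
In the BEC limit,
\begin{equation}
e(x)=e_B(x)+\frac{1+o(1)}{4|x|},\qquad x\to-\infty.
\label{eq:bec}
\end{equation}

We begin with the identity. Fix any function $h_\bk>0$. For real functions $F$
and $G$ of $h$, write $(F,G)=\int_\bk FG$ and
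\[
c_\sigma[F](\br)=\frac1L\sum_\bk F(h_\bk)e^{i\bk\cdot\br}c_{\bk\sigma}.
\]
At equal points $\{c_\sigma[F],c_\sigma[G]^\dagger\}=(F,G)$, and the operator
norm of $c_\sigma[F]$ is $(F,F)^{1/2}$. Put $F_t=e^{-th}$,
$I=\int_\bk(2h_\bk)^{-1}$, and $\xi=b/I$. At each $\br$ define
\begin{equation}
Q_\up(t)=c_\up[hF_t]-\tfrac12c_\dn[F_t]^\dagger\xi,\qquad
Q_\dn(t)=c_\dn[hF_t]+\tfrac12c_\up[F_t]^\dagger\xi,\qquad
R_\sigma(t)=c_\sigma[F_t]\,\xi.
\label{eq:Q}
\end{equation}
Then
\begin{equation}
\sum_{\bk\sigma}h_\bk n_{\bk\sigma}-\frac1I\int d\br\,b^\dagger b
=\sum_\sigma\int_0^\infty\!dt\int d\br\,
\Big(2Q_\sigma^\dagger Q_\sigma+\tfrac12R_\sigma^\dagger R_\sigma\Big).
\label{eq:sos}
\end{equation}
To verify this, expand the right side. The terms without $\xi$ give
$\sum h_\bk n_{\bk\sigma}$, because $2\int_0^\infty h^2e^{-2th}dt=h$. The terms
linear in $\xi$ or $\xi^\dagger$ contain a total derivative,
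\[
\int_0^\infty\!dt\,\big(c_\dn[F_t]c_\up[hF_t]+c_\dn[hF_t]c_\up[F_t]\big)
=-\int_0^\infty\!dt\,\partial_t\big(c_\dn[F_t]c_\up[F_t]\big)=b,
\]
and give $-2b^\dagger b/I$. The remaining terms combine into anticommutators and
give $\xi^\dagger\xi\int_0^\infty(F_t,F_t)\,dt=b^\dagger b/I$. This proves
Eq.~(\ref{eq:sos}). Squares containing cubic fermion operators, and
$t$-integrals for energy denominators, have been used before at weak coupling
\cite{Hastings,GHNS,HSS}. Here they close exactly at every coupling.

The choice $h=\varepsilon+\epsilon_B/2$ makes the left side of
Eq.~(\ref{eq:sos}) equal to $\hat H+N\epsilon_B$. To obtain
Eq.~(\ref{eq:bound}) we flatten $h$ at low momentum. For $s\ge1$, let
\[
h_\bk=\max(\varepsilon_\bk-\mu,D),\qquad D=k_F^2/s,\qquad\mu=(s-2)D.
\]
The summand of $I-1/g$ is $O(k^{-4})$ uniformly in $\Delta$, so
\[
I-\frac1g\ \to\ \frac1{8\pi}\Big[\frac{\mu+D}{D}+\ln\frac{\epsilon_B}{2D}\Big]
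=\frac{s+\ln s-1-2(x-x_0)}{8\pi}.
\]
If $s$ is below the root in Eq.~(\ref{eq:bound}), then eventually $g<1/I$.
Equation~(\ref{eq:sos}) and $n_{\bk\sigma}\le1$ now give
\[
\hat H\ge\sum_{\bk\sigma}(\varepsilon_\bk-h_\bk)n_{\bk\sigma}
\ge2\mu N-2\sum_\bk(\mu+D-\varepsilon_\bk)_+ .
\]
Hence $e\ge2(s-2)/s-(s-1)^2/s^2=1-2/s-1/s^2$, and we let $s$ increase to the
root. The same function of $x$ results from a density-matrix functional of
M\"uller's type \cite{Muller}, with interaction energy density
$-g(\int_\bk\sqrt{n_\bk})^2$.

\begin{table}[h]
\caption{\label{tab:eos}The lower bound (\ref{eq:bound}), compared with the
earlier lower bound, with published AFQMC energies, and with BCS theory.}
\begin{ruledtabular}
\begin{tabular}{ccccc}
$x$ & $e_B$ \cite{Goto} & Eq.~(\ref{eq:bound}) & AFQMC \cite{Shi} & BCS\\
\hline
0.3466 & $-1.261$ & $-1.255$ & $-1.028$ & $-0.261$\\
1.0966 & $-0.281$ & $-0.127$ & $0.096$ & $0.719$\\
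2.3466 & $-0.023$ & $0.447$ & $0.573$ & $0.977$\\
4.3466 & $0.000$ & $0.714$ & $0.767$ & $1.000$\\
6.3466 & $0.000$ & $0.811$ & $0.843$ & $1.000$
\end{tabular}
\end{ruledtabular}
\end{table}

Table~\ref{tab:eos} evaluates the bound. It joins $e_B$ at $x_0$ and rises to
the free-gas value at large $x$. At the couplings shown it is about three to
five times closer to the AFQMC energy than BCS theory is. Since
$s=2x-\ln x+O(1)$, it gives the lower half of Eq.~(\ref{eq:bcs}). The upper
halves of Eqs.~(\ref{eq:bcs}) and (\ref{eq:bec}) are proved in
Appendix~\ref{app:upper}.

The lower half of Eq.~(\ref{eq:bec}) is the most delicate of our results. The
term sought is exponentially small in $|x|$ compared with $e_B$, and one must
exclude states in which the particles gather into dense clusters. In a state of
energy near $-N\epsilon_B$, every square in Eq.~(\ref{eq:sos}) is small.
Smallness of $Q_\sigma$ says that each atom has a partner, and smallness of
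$R_\sigma$ says that other atoms avoid a pair. In Appendix~\ref{app:stiff} we
deduce from these two facts, by anticommutation alone, that the pair field
varies slowly in space. By the Pauli principle it must also be small near every
other atom. In Appendix~\ref{app:bec} we show that meeting both requirements
costs the energy in Eq.~(\ref{eq:bec}). No four-body input is needed.

The bounds also control the contact,
$C_{\rm T}=g^2\int d\br\,\langle b^\dagger b\rangle/(4L^2)$. Use the ground
state at $x$ as a trial state at $x'$. Since $g'/g\to1$ and
$1/g'-1/g\to(x'-x)/4\pi$, along a common subsequence we have
$e(x')\le e(x)+4(x'-x)C_{\rm T}/k_F^4$. Taking $x'=x\pm\sqrt{x\ln x}$ and using
Eq.~(\ref{eq:bcs}) gives
\begin{equation}
\frac{C_{\rm T}}{k_F^4}=\frac1{4x^2}\Big[1+O\Big(\sqrt{\tfrac{\ln x}{x}}\Big)\Big],
\qquad x\to\infty,
\end{equation}
whereas the BCS contact is exponentially small.

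On the BEC side the proof gives information about pairing. The smoothed pair
amplitude $\Phi(\br)$ of Appendix~\ref{app:stiff} satisfies
$\|\Phi(\cdot+\bz)-\Phi\|^2/\|\Phi\|^2=O(\rho z^2/|x|)$, by Eqs.~(\ref{eq:Phi})
and (\ref{eq:palm}). The pairs are therefore coherent over all distances much
shorter than $\sqrt{|x|}$ interparticle spacings. This is weaker than long-range
order, which we do not prove.

In summary, one operator identity yields a closed-form lower bound on the EOS of
the attractive 2D Fermi gas and, with two trial states, its exact leading
behavior at both ends of the crossover. The leading terms of the parametrization
of Ref.~\cite{Shi} are thus properties of the infinite system. In particular,
the dilute gas of composite dimers has, to leading order, the energy of
repulsive elementary bosons. At intermediate coupling our bound is much less
precise than the Monte Carlo estimates, and the subleading terms in both limits
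remain unproved.

\appendix

\section{Variational upper bounds\label{app:upper}}

Throughout the appendices, $C$ denotes constants independent of $x$, $\Delta$,
and (large) $L$. Let $\Psi_0$ be a real eigenfunction of a lattice
Schr\"odinger operator $H_0$, with eigenvalue $E$. For any real function $J$,
\begin{equation}
\langle J\Psi_0|H_0-E|J\Psi_0\rangle
=\sum_{\rm bonds}\Psi_0\Psi_0'\,(J-J')^2/\Delta^2 .
\label{eq:gsr}
\end{equation}
The sum runs over pairs of configurations that differ by one hop, and it carries
the same volume element as the norm.

\emph{BCS limit.} As in Ref.~\cite{LSS}, we use a Jastrow factor in finite
boxes. Divide the torus into equal Dirichlet squares, each holding
$n=x^4+O(1)$ particles per spin. The energies of the squares add. In one square
let $\Psi_0$ be the free ground state, a product of two equal Slater
determinants of sine waves. As $\Delta\to0$ its energy tends to
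$nk_F^2[1+O(n^{-1/2})]$. Its density per spin obeys $\varrho\le C\rho$, and its
equal-spin pair density is at most $\varrho(\br)\varrho(\br')$. With
$k_0^2=\rho x^6$, set
\[
J=1+\sum_{i,j}u(\br_i-\br_j'),\qquad
u(\br)=\tilde g\int_\bk\frac{e^{i\bk\cdot\br}}{2(\varepsilon_\bk+k_0^2)},\qquad
\frac1{\tilde g}=\frac1g-I_0,\qquad
I_0=\int_\bk\frac1{2(\varepsilon_\bk+k_0^2)},
\]
where primes label down spins. In the limit,
$\tilde g=8\pi/\ln(2k_0^2/\epsilon_B)=4\pi/x+O(x^{-2}\ln x)$.

We have $u=\frac12\tilde g\int_0^\infty e^{-tk_0^2}p_t\,dt$, where the lattice
heat kernel obeys $p_t\ge0$ and $\|\nabla p_t\|_1\le Ct^{-1/2}$. Therefore
\[
u\ge0,\qquad\|u\|_1+\|u\|_2^2\le C/k_0^2,\qquad\|\nabla u\|_1\le C/k_0,\qquad
2\|\nabla u\|_2^2\le\tilde g^2I_0 .
\]
In Eq.~(\ref{eq:gsr}) use $\Psi_0\Psi_0'\le(\Psi_0^2+\Psi_0'^2)/2$ and expand
$(J-J')^2$. By Young's inequality the diagonal terms give at most
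$\tilde g^2I_0\int\varrho^2$. The cross terms give at most
$Cn\rho^2\|\nabla u\|_1^2\le Cn\rho x^{-6}$.

At a contact $J\ge1+u(0)=\tilde g/g$, so the interaction gives at most
$-(\tilde g^2/g)\int\varrho^2$. Adding this to the diagonal terms leaves
$-\tilde g\int\varrho^2\le-\tilde gn\rho[1-O(1/n)]$. Finally,
$1\le\|J\Psi_0\|^2\le1+C(y+y^2)$ with $y=n\rho/k_0^2=O(x^{-2})$. Thus
$e\le1-\tilde g/4\pi+O(x^{-2})$, which completes Eq.~(\ref{eq:bcs}).

\emph{BEC limit.} From now on we choose the unit of length so that
$\epsilon_B=2$, and we write
\[
h=\varepsilon+1,\qquad q=E_0+2N .
\]
Then $\ln\rho^{-1/2}=|x|+O(1)$, and Eq.~(\ref{eq:bec}) is the statement
$q/N=[1+o(1)]\pi\rho/|x|$.

The function $\varphi(\br)=\int_\bk e^{i\bk\cdot\br}/(2h_\bk)$ is the two-body
bound state. As $\Delta\to0$ it converges in $L^2$ to the periodization of
$K_0(r)/4\pi$. Take $\Psi_0=\prod_i\varphi(\br_i-\br_i')$, with $H_0$ containing
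only the $N$ interactions within the pairs, and
\[
J=f(\mathbf X_1,\dots,\mathbf X_N)\prod_i\theta(\br_i-\br_i').
\]
Here $\mathbf X_i$ is the midpoint of pair $i$. The smooth cutoff $\theta$
equals 1 for $r\le R/2$ and 0 for $r\ge R$. The function $f$ is smooth and
symmetric, and it vanishes when two midpoints are closer than $3R$.

Different pairs do not interact in this state. The terms produced by
antisymmetrization have separated supports, so antisymmetrization does not
change the energy. Letting $\Delta\to0$ in Eq.~(\ref{eq:gsr}) gives
\[
q\le\frac{\int\sum_i|\nabla_if|^2}{2\int f^2}
+2N\frac{\int\varphi^2|\nabla\theta|^2}{\int\varphi^2\theta^2}.
\]
For $R=4|x|$ the last term is at most $CNe^{-R}=O(N\rho^2)$. For the first term
we use the result of Lieb and Yngvason \cite{LY}: hard-disk bosons with kinetic
operator $-\frac12\nabla^2$ and diameter $a_0$ have, in the thermodynamic limit,
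energy per particle $2\pi\rho[1+o(1)]/|\ln\rho a_0^2|$ as $\rho a_0^2\to0$. With
$a_0=3R$,
\begin{equation}
q\le[1+o(1)]\,\pi N\rho/|x| .
\label{eq:qupper}
\end{equation}

\section{Stiffness of the pair field\label{app:stiff}}

Let $\psi$ be a normalized ground state and $\Xi(\br)=\xi(\br)\psi$. We write
$|\cdot|$ for the Fock-space norm. For Fock-valued functions on the torus,
$\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2$, and
$\|\cdot\|_{H^m}$ is the Sobolev norm. Put
\[
W_\up(t)=c_\up[hF_t]\psi-\tfrac12c_\dn[F_t]^\dagger\Xi,\qquad
W_\dn(t)=c_\dn[hF_t]\psi+\tfrac12c_\up[F_t]^\dagger\Xi .
\]
Equation~(\ref{eq:sos}) gives
\begin{equation}
\sum_\sigma\int_0^\infty\!dt\,
\Big(2\|W_\sigma(t)\|^2+\tfrac12\|c_\sigma[F_t]\Xi\|^2\Big)\le q .
\label{eq:budget}
\end{equation}

\emph{Continuum limit.} By Eq.~(\ref{eq:qupper}) we may assume $q\le N$. Then
\begin{equation}
\|\Xi\|^2\le CN,\qquad
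\sum_{h_\bk\ge\Lambda}\langle n_{\bk\sigma}\rangle\le C_0N/\Lambda
\quad(\Lambda\ge1),
\label{eq:tail}
\end{equation}
with an absolute constant $C_0$. For the first bound, integrate
$(F_t,F_t)\|\Xi\|^2=\|c_\dn[F_t]^\dagger\Xi\|^2+\|c_\dn[F_t]\Xi\|^2$ over
$1<t<2$, and use Eq.~(\ref{eq:budget}) and $\|c_\up[hF_t]\psi\|^2\le N$. For the
second, integrate
$\|c_\sigma[hF_t]\psi\|^2\le2\|W_\sigma\|^2+\frac12(F_t,F_t)\|\Xi\|^2$ over
$1/\Lambda<t<2/\Lambda$, using $(F_t,F_t)\le C/t$. This bounds the occupation of
the shell $\Lambda\le h<2\Lambda$ by $CN/\Lambda$, and we sum over dyadic
shells.

Regard the lattice modes as modes of the continuum Fock space, and extend $\Xi$
as a piecewise constant function. By Eq.~(\ref{eq:tail}), along a subsequence
$\Delta\to0$ the state $\psi$ converges in norm and $\Xi$ converges weakly. The
operators $c_\sigma[F_t]$ and $c_\sigma[hF_t]$ converge in norm, locally
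uniformly in $t>0$. By weak lower semicontinuity, the limits obey
Eqs.~(\ref{eq:budget}) and (\ref{eq:tail}) with $h=k^2+1$. We work with these
limits from now on. After exchanging the spins and the sign of $\Xi$ if
necessary,
\begin{equation}
\int_0^\infty\!dt\,\|W_\up(t)\|^2\le q/4 .
\label{eq:half}
\end{equation}

Let $\cA$ be the set of functions $F=\int\omega(t)F_t\,dt$ with real
$\omega\in C_c^\infty(0,\infty)$. Integration by parts shows $h\cA\subset\cA$.
We write
\[
A\simeq B\quad\text{if}\quad\|A-B\|_{H^{-m}}\le C\sqrt q\ \text{ for some fixed }m .
\]
This relation is preserved by differentiation. It is also preserved by
multiplication by $c_\sigma[F]$, $c_\sigma[F]^\dagger$, or their derivatives,
for $F\in\cA$, since all derivatives of these fields are bounded operators.
Equation~(\ref{eq:budget}) and the Schwarz inequality in $t$ give, for
$F\in\cA$,
\begin{equation}
c_\up[hF]\psi\simeq\tfrac12c_\dn[F]^\dagger\Xi,\qquad
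c_\dn[hF]\psi\simeq-\tfrac12c_\up[F]^\dagger\Xi,\qquad
c_\sigma[F]\,\Xi\simeq0 .
\label{eq:rules}
\end{equation}

\emph{Higher partial waves.} The last relation concerns only $s$-wave orbitals
centered on the pair. We claim that for all multi-indices $\alpha,\beta$ and all
$G\in h\cA$,
\begin{equation}
(\partial^\alpha c_\dn[G])\,\partial^\beta\Xi\simeq0 .
\label{eq:waves}
\end{equation}
By the Leibniz rule it suffices to treat $\beta=0$. We use induction on
$|\alpha|$, the case $\alpha=0$ being in Eq.~(\ref{eq:rules}).

Write $G=hF^{(1)}\ne0$, and pick $F^{(2)}\in\cA$ linearly independent of
$F^{(1)}$. The matrix $(hF^{(i)},F^{(j)})$ is positive definite, uniformly for
large $L$. So there is a combination $F^{(3)}$ of the two, with bounded
coefficients, such that $(hF^{(3)},F^{(1)})=0$ and $(hF^{(3)},F^{(2)})=-2$. Put
$u_i=c_\dn[hF^{(i)}]$ for $i=1,2$, and $w=c_\up[hF^{(3)}]$. From
Eq.~(\ref{eq:rules}),
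\[
u_1u_2\psi\simeq0,\qquad wu_1\psi\simeq0,\qquad wu_2\psi\simeq\Xi .
\]
Expand $0\simeq w\,\partial^\alpha(u_1u_2\psi)$ by the Leibniz rule. The two
extreme terms are
\[
-(\partial^\alpha u_1)wu_2\psi\simeq-(\partial^\alpha u_1)\Xi,\qquad
(\partial^\alpha u_2)wu_1\psi\simeq0 .
\]
Every other term is a multiple of
\[
(\partial^{\alpha'}u_1)(\partial^{\alpha''}u_2)w\psi\simeq
\tfrac12(\partial^{\alpha'}u_1)(\partial^{\alpha''}u_2)\,
c_\dn[F^{(3)}]^\dagger\Xi,\qquad|\alpha'|,|\alpha''|<|\alpha| .
\]
After normal ordering, each piece has $\partial^{\alpha'}u_1$ or
$\partial^{\alpha''}u_2$ acting on $\Xi$, and is $\simeq0$ by the induction
hypothesis. This proves Eq.~(\ref{eq:waves}).

\emph{A formula for the gradient.} Let $\cL=\partial_t+1-\nabla^2$ and
$v_t=c_\dn[F_t]$. Since $\cL$ annihilates both $v_t^\dagger$ and $c_\up[hF_t]$,
we have, as distributions,
\begin{equation}
\cL W_\up=\nabla v_t^\dagger\cdot\nabla\Xi+\tfrac12v_t^\dagger\nabla^2\Xi .
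\label{eq:heat}
\end{equation}
Take a finite sum $G_t=\sum_i\omega_i(t)G^{(i)}$ with
$\omega_i\in C_c^\infty(0,\infty)$ and $G^{(i)}\in h\cA$. Put $a_t=c_\dn[G_t]$
and
\[
\lambda=\int dt\int_\bk k_1^2G_tF_t,\qquad
\nu=\int dt\int_\bk k_1^2(hG_t-\partial_tG_t)^2,\qquad
\cN=\int_\bk\frac1{4h^2}.
\]
Multiply Eq.~(\ref{eq:heat}) by $\partial_ja_t$, normal order, and integrate over
$t$. Because $\{\partial_ja_t,v_t^\dagger\}=0$ and
$\int dt\,\{\partial_ja_t,\partial_iv_t^\dagger\}=\lambda\delta_{ij}$,
\begin{equation}
\lambda\,\partial_j\Xi=\int dt\,(\partial_ja_t)\,\cL W_\up+E_j,\qquad
E_j=\int dt\Big[\sum_i(\partial_iv_t^\dagger)(\partial_ja_t)\partial_i\Xi
+\tfrac12v_t^\dagger(\partial_ja_t)\nabla^2\Xi\Big].
\label{eq:grad}
\end{equation}
By Eq.~(\ref{eq:waves}), $E_j$ is a finite sum of terms
$(\partial^\alpha c_\dn[F])^\dagger A$ with $F\in\cA$ and $A\simeq0$.

We now choose $G_t$. In infinite volume $\cN=1/16\pi$, and the function
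$te^{-th}/2h$ would give $\lambda=\nu=\int_\bk k_1^2/8h^3=1/128\pi$. This
function vanishes at $t=0$, and it can be approximated by allowed sums in the
norm $[\int dt\int_\bk k_1^2(h^2G_t^2+(\partial_tG_t)^2)]^{1/2}$. Indeed,
$C_c^\infty$ is dense in $H_0^1(0,\infty)$, and $h\cA$ is dense among radial
functions in $L^2(k^2h^2d\bk)$ by uniqueness of the Laplace transform. Both
$\lambda$ and $\nu$ are continuous in this norm. Given $\eta>0$, we can
therefore fix $G_t$ so that, for large $L$, $\lambda$ is bounded away from zero
and
\begin{equation}
\cN\nu/(4\lambda^2)\le2+\eta .
\label{eq:mass}
\end{equation}
The number 2 is the ratio of the dimer mass to the atomic mass.

The first term in Eq.~(\ref{eq:grad}) is $\simeq0$, by Eq.~(\ref{eq:budget}) and
integration by parts in $t$. Hence $\nabla\Xi\simeq0$. The smoothed pair
amplitude $\Phi=\sqrt{\cN}\,e^{\nabla^2}\Xi$ therefore satisfies, for every $m$,
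\begin{equation}
\Phi\simeq\sqrt{\cN}\,\Xi,\qquad\|\nabla\Phi\|_{H^m}\le C\sqrt q,\qquad
\|\Phi\|^2\le CN .
\label{eq:Phi}
\end{equation}

\emph{Smeared relations.} Let $\kappa$ be a real Schwartz function, $F\in\cA$,
and $\Phi_\bz(\br)=\Phi(\br+\bz)$. For every $m$,
\begin{equation}
\big\|(\kappa*c_\sigma[F])\Phi_\bz\big\|_{H^m}
+\Big\|(\kappa*c_\up[hF])\psi
-\frac{(\kappa*c_\dn[F])^\dagger\Phi_\bz}{2\sqrt{\cN}}\Big\|_{H^m}
\le C(1+z)\sqrt q .
\label{eq:smear}
\end{equation}
To see this, replace $\Phi(\br+\bz)$ by $\Phi(\br-\by)$ under the integral
$\int d\by\,\kappa(\by)$. By Eq.~(\ref{eq:Phi}) the cost is at most
$C\sqrt q\int d\by\,|\kappa(\by)||\by+\bz|$. What remains is the convolution of
$\kappa$ with a function that is $\simeq0$, and this convolution maps any
Sobolev space boundedly into $H^m$. In particular,
\begin{equation}
\|(\partial^\alpha c_\dn[F])\Phi\|_{H^m}\le C\sqrt q\qquad(F\in\cA),
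\label{eq:downsmall}
\end{equation}
because $\partial^\alpha c_\dn[F]=\kappa*c_\dn[e^{t_0h}F]$, where $\kappa$ is a
derivative of a Gaussian and $e^{t_0h}F\in\cA$ for small $t_0>0$.

\section{Lower bound in the BEC limit\label{app:bec}}

We fix small numbers $\eta$, $d$, $\delta$, and then a large number $K$.
Constants may depend on $\eta$, $d$, $\delta$, but not on $K$. The symbol
$o(\cdot)$ refers to $x\to-\infty$, taken after $L\to\infty$.

\emph{Positions of the other atoms.} Cover the torus by square cells of side
$d$, centered at points $\by$. (We adjust $d$ by $O(1/L)$ so that it divides
$L$.) Let $\chi$ be real, even, smooth, compactly supported, and equal to 1 on
the unit disk, with
$\sum_{\mathbf n\in\mathbb Z^2}\chi(\mathbf p+2\pi\mathbf n)^2=1$, as in Meyer's
construction \cite{Meyer}. The operators
\[
c_\by=\frac dL\sum_\bk\chi(d\bk)e^{i\bk\cdot\by}c_{\bk\up}
\]
annihilate orthonormal orbitals whose span contains all plane waves with
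$k\le1/d$. Let $P_S$ project on the states in which exactly the orbitals
$\by\in S$ are occupied. These projections commute with all down-spin operators.
We write $\mathbb E$ for the average over $S$ with probabilities $|P_S\psi|^2$,
and put $p(S,\br)=|P_S\Phi(\br)|^2$. By Eq.~(\ref{eq:tail}),
\begin{equation}
\mathbb E\,\#S\ge(1-C_0d^2)N .
\label{eq:count}
\end{equation}

Fix a positive $F\in\cA$. Apply Eq.~(\ref{eq:smear}) with
$\hat\kappa=d\chi(d\bk)/F$ in the first term and with
$\hat\kappa=d\chi(d\bk)/(hF)$ in the second. The Sobolev inequality
$\sum_\by|A(\by)|^2\le C\|A\|_{H^2}^2$ then gives
\begin{align}
\sum_\by|c_\by\Phi(\by+\bz)|^2=\sum_S\sum_{\by\in S}p(S,\by+\bz)
&\le C(1+z)^2q,\label{eq:core}\\
\sum_\by|c_\by\psi-\bar c_\by^\dagger\Phi(\by+\bz)|^2&\le C(1+z)^2q .
\label{eq:tag}
\end{align}
Here $\bar c_\by$ is the down-spin annihilator with form factor
$d\chi(d\bk)/(2h\sqrt{\cN})$, and its norm is at most $d$.

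\emph{From the Pauli hole to a soft potential.} This step plays the role of
Dyson's lemma \cite{Dyson,LY}. Let $\ell=\delta\rho^{-1/2}$. For each $S$ choose
a maximal subset $S'$ whose points are more than $2\ell$ apart. Let $\vartheta$
be smooth, rise monotonically from 0 to 1 on $[1,2]$, and fall monotonically
back to 0 on $[\ell/2,\ell]$, in each case as a rescaled fixed profile. Define
\[
f(\br)=K+\int_0^r\frac{\vartheta(r')}{r'}\,dr',\qquad
\mathbf Y(\br)=\sum_SP_S\sum_{\by\in S'}\nabla\ln f(\br-\by),\qquad
\mathbf Z=\mathbf Y\Phi .
\]
For each $S$, the terms in $\mathbf Y$ have disjoint supports, and
\[
|\partial^\alpha\nabla\ln f(\bz)|\le
\frac{C}{(1+z)^{1+|\alpha|}\,[K+\ln(1+z)]}.
\]
Thus $\mathbf Y$ and its derivatives are bounded by $C/K$. For $|\alpha|\ge1$,
Eq.~(\ref{eq:core}) gives
\[
\|(\partial^\alpha\mathbf Y)\Phi\|^2\le
Cq\int\frac{d\bz}{(1+z)^2[K+\ln(1+z)]^2}\le\frac{Cq}K .
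\]
Together with Eq.~(\ref{eq:Phi}), this shows that for every $m$
\begin{equation}
\|\nabla\mathbf Z\|_{H^m}\le C\sqrt{q/K}.
\label{eq:slow}
\end{equation}

Take the inner product of Eq.~(\ref{eq:grad}) with $Z_j$, sum over $j$, and move
$\cL$ to the left. The first term becomes $\int dt\,\langle T_t,W_\up\rangle$,
where
\[
T_t=\sum_j\Big\{(\partial_jc_\dn[hG_t-\partial_tG_t])^\dagger Z_j
-2\nabla(\partial_ja_t)^\dagger\cdot\nabla Z_j
-(\partial_ja_t)^\dagger\nabla^2Z_j\Big\}.
\]
On the range of $P_S$, $\mathbf Y(\br)$ is a numerical vector, so the first part
of $T_t$ is a single creation operator applied to $P_S\Phi(\br)$. The norm of
this part in $L^2(dt\,d\br)$ is therefore at most $\sqrt\nu\|\mathbf Z\|$. The
rest of $T_t$ has norm at most $C\sqrt{q/K}$, by Eq.~(\ref{eq:slow}).

Each term of $E_j$ contributes
$\langle Y_j(\partial^\alpha c_\dn[F])\Phi,A\rangle$ with $A\simeq0$. This is
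$O(q/K)$ by Eq.~(\ref{eq:downsmall}). Replacing $\sqrt{\cN}\,\Xi$ by $\Phi$
costs $|\langle\nabla\cdot\mathbf Z,\Phi-\sqrt{\cN}\,\Xi\rangle|\le Cq/\sqrt K$.
With Eqs.~(\ref{eq:half}) and (\ref{eq:mass}) we obtain
\[
|\langle\mathbf Z,\nabla\Phi\rangle|\le
\sqrt{(2+\eta)q}\;\|\mathbf Z\|+Cq/\sqrt K .
\]
Completing the square and integrating by parts, we find
\begin{equation}
\Big(2+\eta+\frac C{\sqrt K}\Big)q\ge
2\,{\rm Re}\langle\mathbf Z,\nabla\Phi\rangle-\|\mathbf Z\|^2
=\sum_S\int d\br\,p(S,\br)\sum_{\by\in S'}
\Big(\!-\frac{\nabla^2f}{f}\Big)(\br-\by).
\label{eq:dyson}
\end{equation}

Here $-\nabla^2f/f=-\vartheta'(r)/(rf)$. Its negative part is at most $C/K$ and
is supported in $r\le2$. By Eq.~(\ref{eq:core}) it contributes $O(q/K)$. Its
positive part $U$ obeys $\int U\ge2\pi/(K+\ln\ell)$ and $U/\int U\le C\rho$. For
a probability density $u$, define
\[
M[u]=\sum_S\int d\br\,p(S,\br)\sum_{\by\in S'}u(\br-\by),
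\]
and put $M=M[U/\int U]$. Fixing $K$ large enough, we have
\begin{equation}
(1+\eta)\,q\ge\frac{\pi M}{K+\ln\ell}=[1+o(1)]\,\frac{\pi M}{|x|}.
\label{eq:qM}
\end{equation}
It remains to show that $M$ is not appreciably smaller than $N\rho$. We may
assume $M\le N\rho$.

\emph{The shape of the potential is immaterial.} Call a probability density $u$
admissible if $u\le C\rho$ and $u$ is supported in $r\le C\rho^{-1/2}$. Because
the points of $S'$ are separated, $\sum_{\by\in S'}u(\br-\by)\le C\rho$ for such
$u$. For $z\le C\rho^{-1/2}$, Eqs.~(\ref{eq:Phi}) and (\ref{eq:qupper}) give
\[
\sum_S\int d\br\,|p(S,\br+\bz)-p(S,\br)|\le2z\|\Phi\|\,\|\nabla\Phi\|
=O(N/\sqrt{|x|}).
\]
Hence $M[u*u']=M[u]+o(N\rho)$ for admissible $u$ and $u'$. Convolution is
symmetric, so
\begin{equation}
M[u]=M+o(N\rho)\qquad\text{for every admissible }u .
\label{eq:flat}
\end{equation}

\emph{Comparison with the ground state.} Let $0\le\Theta(S,\br)\le1$. Apply the
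operator $\sum_S\Theta(S,\br)^{1/2}P_S$ to the vectors in Eq.~(\ref{eq:tag}),
with $\br=\by+\bz$ averaged over the cell of $\by$. This operator commutes with
$\bar c_\by^\dagger$, whose norm is at most $d$. Also
$|P_{S\setminus\by}\,c_\by\psi|=|P_S\psi|$ for $\by\in S$. The triangle
inequality then gives
\begin{equation}
\mathbb E\sum_{\by\in S}\frac1{d^2}\int_{{\rm cell}(\by)}\!d\br\,
\Theta(S\setminus\by,\br)
\le\sum_S\int d\br\,p(S,\br)\,\Theta(S,\br)+o(N).
\label{eq:palm}
\end{equation}

\emph{Absence of clusters.} Call a point of $S$ isolated if no other point of
$S$ lies within $2\ell$ of it. Let $n_{\rm iso}$ be the number of isolated
points. If $\by$ is not isolated, then by maximality its whole cell lies within
$5\ell$ of $(S\setminus\by)'$. Take $\Theta(S,\br)$ to be the indicator of
${\rm dist}(\br,S')\le5\ell$. Then
$\Theta\le25\pi\ell^2\sum_{\by\in S'}u(\br-\by)$, with $u$ uniform on a disk of
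radius $5\ell$. By Eqs.~(\ref{eq:flat}) and (\ref{eq:palm}), the mean number of
points that are not isolated is at most $25\pi\ell^2M+o(N)$. With $M\le N\rho$
and Eq.~(\ref{eq:count}),
\begin{equation}
\mathbb E\,n_{\rm iso}\ge(1-C_0d^2-25\pi\delta^2)N-o(N).
\label{eq:iso}
\end{equation}

\emph{Counting pairs.} Now let $u$ be the convolution with itself of the uniform
density on a disk of area $1/(\delta\rho)$. It is admissible, its Fourier
transform is nonnegative, $u(0)=\delta\rho$, and $|\nabla u|\le C\rho^{3/2}$.
Apply Eq.~(\ref{eq:palm}) to $\Theta=(C\rho)^{-1}\sum_{\by'\in S'}u(\br-\by')$.
Every isolated point of $S$ other than $\by$ belongs to $(S\setminus\by)'$.
Replacing $\br$ by the cell center $\by$ costs $O(N\rho^{3/2})$. Therefore
\[
M+o(N\rho)\ \ge\ \mathbb E\sum_{\by\ne\by'\ {\rm isolated}}u(\by-\by')
\ \ge\ \frac{(\mathbb E\,n_{\rm iso})^2}{L^2}-\delta\rho N .
\]
In the last step we restored the diagonal terms, kept only the zero Fourier
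mode, and used Jensen's inequality. Combining this with Eqs.~(\ref{eq:qM}) and
(\ref{eq:iso}),
\[
\liminf_{x\to-\infty}\frac{|x|\,q}{\pi N\rho}\ \ge\
\frac{(1-C_0d^2-25\pi\delta^2)^2-\delta}{1+\eta}.
\]
The left side does not depend on $\eta$, $d$, or $\delta$, so it is at least 1.
Together with Eq.~(\ref{eq:qupper}), this proves Eq.~(\ref{eq:bec}).

\end{document}
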